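\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{question}[theorem]{\indent\sc Question}
\numberwithin{equation}{section}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Domains of holomorphy in normal Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an open subset of a normal Stein surface which is locally Stein at every non-singular boundary point.
We show that $\Omega$ is Stein unless its complement has an isolated point.
The proof takes place near the exceptional curve of a resolution, and uses logarithmic weights resembling those of Ueda theory for curves with nodes.
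As applications, we answer a question of Grauert and Remmert by showing that every domain of holomorphy in a normal Stein surface is Stein, and we solve the union problem for Stein spaces of dimension two, as conjectured by Col\c{t}oiu.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a normal Stein surface and $\Omega\subset Y$ be an open subset.
We say that $\Omega$ is locally Stein at a point $p$ if $\Omega\cap V$ is Stein for some neighborhood $V$ of $p$.
Andreotti and Narasimhan \cite{AN} proved that $\Omega$ is Stein if it is locally Stein at every boundary point, including the singular ones.
In natural situations, however, this hypothesis can be checked only at non-singular points.
Our main conclusion is that nothing has to be assumed at a singular point, apart from an obviously necessary condition.

\begin{theorem}\label{thm:main}
An open subset $\Omega$ of a normal Stein surface $Y$ is Stein if and only if it is locally Stein at every point of $\partial\Omega\cap Y_{\rm reg}$ and $Y\setminus\Omega$ has no isolated point.
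\end{theorem}

Theorem \ref{thm:main} applies to the following two problems.
The first was raised by Grauert and Remmert (\cite{GR}, see \cite[\S 4]{C}).
The second is the two-dimensional case of the union problem \cite{FN}, and its affirmative answer is \cite[Conjecture 2]{C}.

\begin{question}\label{q}
$(i)$ Is every domain of holomorphy in a normal Stein surface Stein?\\
$(ii)$ Let $\Omega_1\subset\Omega_2\subset\cdots$ be Stein open subsets of a reduced Stein space of dimension two. Is $\bigcup_j\Omega_j$ Stein?
\end{question}

\begin{corollary}\label{cor}
Both parts of Question \ref{q} have affirmative answers.
\end{corollary}

Simha \cite{Sim} proved Theorem \ref{thm:main} when $Y\setminus\Omega$ is a curve.
The work of Col\c{t}oiu and Tib\u{a}r \cite{CT1} on the universal covering of a punctured surface singularity answers Question \ref{q} $(i)$ under topological assumptions, for example when $\Omega$ is locally simply connected near the singular points (see \cite[\S 4]{C}).
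They also showed that the union in $(ii)$ has the discrete disc property \cite{CT2}.
Statements in the direction of Corollary \ref{cor} were announced in the preprint \cite{A}. The later survey \cite{C} records both problems as open, and we do not use \cite{A}.

Theorem \ref{thm:main} and the answer to $(i)$ fail in dimension three.
Indeed, the complement of the plane $\{x=z=0\}$ in the cone $\{xy=zw\}$ is a domain of holomorphy, but it contains a punctured plane as a closed subvariety.
In dimension four even local Steinness at all points is insufficient, as Kusakabe and Ohsawa \cite{KO} recently showed.

We work near the exceptional curve $A$ of a resolution of a point $o\in Y$. This is a compact curve with nodes.
In \S 3 we define a function $r$, the \emph{depth}, which is comparable to $-\log{\rm dist}(\cdot,o)$ and for which $\theta:=-dd^cr$ is a K\"ahler form.
Thus $U_a:=\{r>a\}$ is a punctured neighborhood of $o$. The number $a$ is always assumed to be large.
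We also define a distance $\delta_X\leq 1$ to a closed subset $X\subset U_a$.
A closed set is \emph{pseudoconcave} if its complement is locally Stein, and its depth is the supremum of $r$ on it.

Theorem \ref{thm:main} rests on two results. The first is a form of Oka's lemma.

\begin{theorem}\label{thm:dist}
There is a constant $C_0$ such that, for every pseudoconcave subset $X$ of $U_a$, there is a $C^\infty$ function $u_X\geq0$ on $U_{a+C_0}\setminus X$ with
\[
|u_X+\log\delta_X|\leq C_0,\qquad dd^cu_X\geq-\frac{C_0}{r}\,\theta .
\]
\end{theorem}

The second says that compact pieces of hulls cannot approach $o$.

\begin{theorem}\label{thm:depth}
Let $K$ and $F$ be disjoint closed subsets of $U_a$. Assume that $K$ is pseudoconcave and of infinite depth.
Then there is a common bound for the depths of all pseudoconcave subsets of $U_a$ which are contained in $F$ and have finite depth.
\end{theorem}

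The proof of Theorem \ref{thm:dist} resembles Koike's proof of \cite[Theorem 1.6]{K}, which extends work of Ueda \cite{U83}, \cite{U91}.
Near a curve with nodes whose normal bundle has no flat metric, Koike writes down functions of the logarithms of the coordinates chart by chart, makes their discrepancies negligible, and applies the maximum principle to a function whose complex Hessian has exactly one negative eigenvalue.
We patch chart by chart as Koike does, and work with a function of two points near $A$. No theorem of \cite{K} is needed.
The usual curvature estimates for the boundary distance (\cite{T}, \cite{E}) would give an error term $-C\theta$. The extra factor $1/r$ is essential for us.

For Theorem \ref{thm:depth}, we separate two pseudoconcave sets by a function of least weighted energy.
Here we use the $\partial\db$-Bochner formula of Siu \cite{Siu}, tested against auxiliary functions as in Berndtsson \cite{B}.
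This step was suggested by the study of K\"ahler manifolds with several ends \cite{NR} and by the Hodge index theorem for harmonic currents \cite{FS}.
It bounds the total energy in the directions pointing to $o$.
We then show that every new scale of depth would cost a definite amount of this energy.

In \S 2 we collect properties of pseudoconcave sets, and in \S 3 we define the depth and the distance.
Theorems \ref{thm:dist} and \ref{thm:depth} are proved in \S 4 and \S 5.
Theorem \ref{thm:main} and Corollary \ref{cor} are deduced in \S 6.

\section{Pseudoconcave sets}

We write $dd^c=i\partial\db$ and abbreviate plurisubharmonic to psh.
For a $(1,0)$-form $\alpha$ we put $|\alpha|^2:=i\alpha\wedge\overline\alpha$.
Real $(1,1)$-forms are identified with Hermitian forms, so that $|\alpha|^2(\xi)=|\alpha(\xi)|^2$.
The following characterization is standard (see \cite{Sl}).

\begin{lemma}\label{lem:slod}
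A closed subset $X$ of a complex manifold of dimension at least two is pseudoconcave if and only if no locally defined $C^\infty$ function whose complex Hessian has at least two positive eigenvalues has a local maximum on $X$.
\end{lemma}

Such a local maximum can always be made strict. Hence closures of unions, and local Hausdorff limits, of pseudoconcave sets are pseudoconcave.
We say that a closed set $H\subset\Omega$ is \emph{pseudoconcave off} a compact set $L$ if $H\setminus L$ is pseudoconcave in $\Omega\setminus L$.

\begin{lemma}\label{lem:stein}
Let $\Omega$ be a non-singular surface with a positive $C^\infty$ strictly psh function.
Assume that, for each compact $L\subset\Omega$, the union of all compact sets which are pseudoconcave off $L$ has compact closure $Z(L)$.
Then $\Omega$ is Stein.
\end{lemma}

\begin{proof}
The set $Z=Z(L)$ contains $L$ and is pseudoconcave off $L$.
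Let $V\supset Z$ be compact. Consider the continuous psh functions $u\geq0$ defined near $V$ with $u|_Z=0$, and let $Z'$ be their common zero set in $V$.

We claim that $Z'$ is pseudoconcave off $Z$.
Otherwise there are a closed ball $B$ disjoint from $Z$, centered at some $p\in Z'$, and a smooth psh function $q$ near $B$ with $q(p)>0$ and $q<0$ on $Z'\cap\partial B$.
By compactness, one of the functions $u$ exceeds $q$ on $V\cap\partial B$.
Replacing $u$ by $\max(u,q)$ on $B$ contradicts $p\in Z'$.
It follows that $Z'$ is pseudoconcave off $L$, and so $Z'=Z$.

Now exhaust $\Omega$ by sets $Z_j=Z(L_j)$ with $Z_j\subset{\rm int}\,Z_{j+1}$.
By the above we can choose successively continuous psh functions $u_j\geq0$ near $Z_{j+2}$ such that $u_j=0$ on $Z_j$, $u_j\geq j$ on $Z_{j+2}\setminus{\rm int}\,Z_{j+1}$, and $u_{j+1}>u_j$ on $\partial Z_{j+2}$.
Then $z\mapsto\max\{u_j(z)\mid z\in Z_{j+2}\}$ is a continuous psh exhaustion.
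Adding the strictly psh function, we see that $\Omega$ is Stein by the theorem of Grauert and Narasimhan \cite{N1}.
\end{proof}

\section{Definition of the depth and the distance}

Let $o$ be a point of a normal surface $Y$.
Take a resolution $M$ of a neighborhood of $o$ such that the fiber $A=\bigcup_\nu A_\nu$ over $o$ is a curve with non-singular components and only nodes.
The curve $A$ is connected. We identify $M\setminus A$ with a punctured neighborhood of $o$.

Fix finitely many coordinate systems $(w_1,w_2)$, each defined near the closed unit bidisc, such that the interiors of the bidiscs $B=\{|w_1|,|w_2|\leq e^{-2}\}$ cover $A$.
We call these bidiscs \emph{charts}, and take them of two kinds.
In a \emph{nodal} chart $A=\{w_1w_2=0\}$, and the closed unit bidiscs of different nodal charts are disjoint.
In a \emph{regular} chart $A=\{w_1=0\}$.
Estimates in a chart are always meant on $B^*=\{|w_1|,|w_2|\leq e^{-1}\}$ and sufficiently near $A$.
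Put
\[
\zeta_1=-\log w_1,\qquad
\zeta_2=\begin{cases}-\log w_2&(\text{nodal chart})\\ w_2&(\text{regular chart}),\end{cases}
\qquad y_j={\rm Re}\,\zeta_j .
\]
In a nodal chart we write $|y|=(y_1^2+y_2^2)^{1/2}$.

Let $\ell_\nu=-\log|s_\nu|$, where $s_\nu$ is the canonical section of $\mathcal{O}_M(A_\nu)$.
We choose the metric so that, on the unit bidisc of a nodal chart, $\ell_\nu=y_j$ if $A_\nu=\{w_j=0\}$, and $\ell_\nu=0$ if $A_\nu$ does not pass through the node.
The forms $dd^c\ell_\nu$ extend smoothly across $A$.
Since $A$ is exceptional, there are positive integers $m_\nu$ and a smooth function $f$ such that $\omega_0:=dd^c(f-\sum m_\nu\ell_\nu)$ is a K\"ahler form near $A$ (\cite{G}).
The form $\omega_1:=\omega_0+\sum|\partial\ell_\nu|^2$ is comparable to $|d\zeta_1|^2+|d\zeta_2|^2$ in each chart.

By convexity, $|\ell|:=(\sum\ell_\nu^2)^{1/2}$ satisfies $dd^c|\ell|\geq-C\omega_0$.
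Fix $0<c_0<1/2$ with $c_0\,dd^c|\ell|\geq-\omega_0/2$.

\begin{definition}
Put $\rho=\sum m_\nu\ell_\nu-f-c_0|\ell|$. The {\bf depth} is $r:=\rho+\log\rho$. We write $\theta:=-dd^cr$ and $U_a:=\{r>a\}\subset M\setminus A$.
\end{definition}

The depth is comparable to $|y|$ in a nodal chart and to $y_1$ in a regular chart.

\begin{lemma}\label{lem:forms}
Near $A$ we have
\[
\theta+|\partial r|^2\leq C\omega_1,\qquad
\omega_0+r^{-2}|\partial r|^2\leq C\theta,\qquad
\omega_1\leq C(r\theta+|\partial r|^2).
\]
In particular $\omega_1\leq Cr^2\theta$. In a nodal chart, $|y_2d\zeta_1-y_1d\zeta_2|^2\leq Cr^3\theta$.
\end{lemma}

\begin{proof}
We have
\[
\theta=(1+\rho^{-1})(\omega_0+c_0\,dd^c|\ell|)+\rho^{-2}|\partial\rho|^2,
\]
and $dd^c|\ell|=|y_2d\zeta_1-y_1d\zeta_2|^2/(4|y|^3)$ in a nodal chart.
This gives every assertion except the third inequality.
For that one, note that in a regular chart $\partial r(\partial_{\zeta_1})$ is bounded away from $0$, and $|d\zeta_2|^2\leq C\theta$.
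In a nodal chart, $\partial r$ is bounded away from $0$ on the unit vector $(y_1\partial_{\zeta_1}+y_2\partial_{\zeta_2})/|y|$, which spans the kernel of $y_2d\zeta_1-y_1d\zeta_2$.
\end{proof}

Fix a smooth conformal metric on $A_{\rm reg}$ which, in each nodal chart, equals $|d\zeta_2|/y_2^2$ on $\{w_1=0\}$ and $|d\zeta_1|/y_1^2$ on $\{w_2=0\}$.
In a regular chart write it as $|dw_2|/b(w_2)$. Put
\[
(\sigma_1,\sigma_2)=\begin{cases}(y_1^2/|y|^2,\ y_2^2/|y|^2)&(\text{nodal chart})\\ (1,\ b(w_2)/y_1^2)&(\text{regular chart}).\end{cases}
\]

\begin{definition}
For $z\in B^*$ and $z'$ in the unit bidisc, put
\[
N_B(z,z')=\left(\frac{|t_1|^2}{\sigma_1(z)^2}+\frac{|t_2|^2}{\sigma_2(z)^2}\right)^{1/2},\qquad t_j=\zeta_j(z)-\zeta_j(z'),
\]
where we use the branches of $t_j$ of least modulus.
The {\bf distance} $\delta_X(z)$ is the infimum of $1$ and of the numbers $N_B(z,z')$ with $z\in B^*$ and $z'\in X$.
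\end{definition}

\begin{lemma}\label{lem:compare}
If $z\in B^*\cap B'^*$ and $0<N_B(z,z')\leq1$, then $N_{B'}(z,z')/N_B(z,z')=1+O(1/r(z))$.
\end{lemma}

\begin{proof}
Distinct charts overlap only away from the nodes.
There we may number the coordinates so that $A=\{w_1=0\}=\{w_1'=0\}$, and the two formulas for $\sigma_j$ agree up to factors $1+O(r^{-2})$.
The transition has the form $\zeta_1'=\zeta_1+g_1(w_1,\zeta_2)$, $\zeta_2'=g_2(w_1,\zeta_2)$ with $g_j$ holomorphic.
Write $N=N_B(z,z')$. Since $|t_2|\leq CNr^{-2}$ and $|w_1(z)-w_1(z')|\leq CNe^{-y_1}$, we get
\[
t_1'=t_1+O(Nr^{-2}),\qquad t_2'=\frac{\partial g_2}{\partial\zeta_2}(0,\zeta_2(z))\,t_2+O(Nr^{-4}).
\]
The lemma follows, since $y_1'=y_1+O(1)$ and the metric on $A_{\rm reg}$ is globally defined.
\end{proof}

\section{Proof of Theorem \ref{thm:dist}}

All constants in this section are independent of $X$ and $a$.
Note that $|r(z)-r(z')|$ is bounded when $N_B(z,z')\leq1$. Thus, for $z\in U_{a+C_0}$ with $C_0$ large, all points $z'$ considered below lie in $U_{a+1}$.

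\subsection{The estimate in one chart}

Fix a chart $B$ and write $N=N_B$. For $z\notin X$ put
\[
\Psi(z,z')=-\log N(z,z')+e^{-r(z')},\qquad
\varphi(z)=\max\Big\{1,\ \sup_{z'\in X,\ N(z,z')\leq1}\Psi(z,z')\Big\}.
\]
The function $\varphi$ is continuous. Where $\varphi>1$, the supremum is attained at a point with $N\leq1/2$.

\begin{lemma}\label{lem:visc}
Let $q$ be a smooth function with $q\geq\varphi$ near $z$ and $q(z)=\varphi(z)>1$. Then, at $z$,
\[
dd^cq\geq-Cr^{-1}\theta-Cr^{-2}e^{-2q}|\partial q|^2 .
\]
\end{lemma}

\begin{proof}
Let $z'\in X$ attain the supremum, so that $N\leq2e^{-q}$. Let $\xi=\sum\xi_j\partial_{\zeta_j}\neq0$ be a tangent vector at $z$. Put
\[
p_j=\frac{|t_j|^2}{\sigma_j^2N^2},\qquad \Theta=\sum_jp_j\,(dd^c\log\sigma_j)(\xi).
\]
Then $p_1+p_2=1$.
With $v_j=\log(|t_j|^2/\sigma_j^2)$, the complex Hessian of $-\log N$ in the variables $(z,z')$ is
\[
\sum_jp_j\,dd^c\log\sigma_j-\tfrac12p_1p_2|\partial(v_1-v_2)|^2 .
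\]
The last term has rank at most one, and by continuity this remains true where $t_1t_2=0$.

Let $\Delta$ be a small disc through $z$ tangent to $\xi$.
The function $\Psi-q$ has a local maximum at $(z,z')$ on $\Delta\times X$, which is pseudoconcave in the threefold $\Delta\times U_a$.
Since $e^{-r}$ is strictly psh, its Hessian would have two positive eigenvalues if $dd^cq(\xi)<\Theta$.
So Lemma \ref{lem:slod} gives $dd^cq(\xi)\geq\Theta$.

It remains to estimate $\Theta$. The first order condition at the maximum is
\[
\partial q(\xi)=-\frac12\sum_j\frac{\overline{t_j}\,\xi_j}{\sigma_j^2N^2}+\sum_jp_j\,\partial\log\sigma_j(\xi).
\]
Hence the numbers $e_j:=\sqrt{p_j}\,|\xi_j|/\sigma_j$ satisfy
\begin{equation}\label{eq:first}
|e_1-e_2|\leq2N\Big(|\partial q(\xi)|+\Big|\sum_jp_j\,\partial\log\sigma_j(\xi)\Big|\Big).
\end{equation}

In a regular chart, (\ref{eq:first}) gives $e_2^2\leq C\omega_1(\xi)+CN^2|\partial q(\xi)|^2$.
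As $-\log y_1$ is psh, $\Theta\geq-Cp_2|\xi_2|^2\geq-Cr^{-4}e_2^2$. The assertion follows from $\omega_1\leq Cr^2\theta$.

In a nodal chart, $\sigma_1+\sigma_2=1$. Put $x_j=\xi_j/y_j$ and $\mu_j=(p_j/\sigma_j)^{1/2}$. Direct differentiation gives
\begin{align*}
\partial\log\sigma_j(\xi)&=x_j-\sigma_1x_1-\sigma_2x_2,\\
dd^c\log\sigma_j(\xi)&=\tfrac12\left(\sigma_1|x_1|^2+\sigma_2|x_2|^2-|x_j|^2\right)-\sigma_1\sigma_2|x_1-x_2|^2 .
\end{align*}
Since $p_2-\sigma_2=\sigma_1\sigma_2(\mu_2^2-\mu_1^2)$, we obtain
\[
\Theta=-\sigma_1\sigma_2\left(|x_1-x_2|^2+\tfrac12(\mu_2^2-\mu_1^2)(|x_2|^2-|x_1|^2)\right).
\]
Let $e=\big|\mu_2|x_2|-\mu_1|x_1|\big|$. We claim that
\[
(\mu_2^2-\mu_1^2)(|x_2|^2-|x_1|^2)\leq4e^2 .
\]
By symmetry we may assume $\mu_2>\mu_1$ and $|x_2|>|x_1|$.
Then $e$ is at least $(\mu_2-\mu_1)|x_2|$ and at least $\mu_2(|x_2|-|x_1|)$, which proves the claim.

As $e_j=|y|\,\mu_j|x_j|$, the inequality (\ref{eq:first}) gives $e\leq2N|y|^{-1}(|\partial q(\xi)|+|x_1-x_2|)$. Therefore
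\[
\Theta\geq-C\sigma_1\sigma_2|x_1-x_2|^2-CN^2r^{-2}|\partial q(\xi)|^2 .
\]
Finally, $\sigma_1\sigma_2|x_1-x_2|^2=|y_2\xi_1-y_1\xi_2|^2/|y|^4\leq C\theta(\xi)/r$ by Lemma \ref{lem:forms}.
\end{proof}

\subsection{Patching}

Put $u_B=\varphi+e^{-\varphi}$. For $q$ as in Lemma \ref{lem:visc} and $r$ large,
\[
dd^c(q+e^{-q})=(1-e^{-q})\,dd^cq+e^{-q}|\partial q|^2\geq-C\theta/r .
\]
At a point where $\varphi=1$ the function $u_B$ takes its minimum.
Thus every smooth function touching $u_B$ from above has Hessian at least $-C\theta/r$ at the point of contact.
By the characterization of psh functions through such test functions, $dd^cu_B\geq-C\theta/r$ as currents.

By Lemma \ref{lem:compare}, $|u_B-u_{B'}|<C_1/r$ on $B^*\cap B'^*$ for some $C_1$.
Take a smooth function $0\leq\chi_B\leq1$ on $M$ which equals $1$ on $B$ and is supported in the interior of $B^*$.
Lemma \ref{lem:forms} gives
\[
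dd^c(\chi_B/r)\geq-Cr^{-1}\omega_0-Cr^{-3}|\partial r|^2\geq-C\theta/r .
\]
Let $u(z)$ be the maximum of $u_B(z)+C_1\chi_B(z)/r(z)$ over the charts with $z\in B^*$.
The term of $B$ does not attain the maximum near $\partial B^*$.
Hence $u$ is continuous, $dd^cu\geq-C\theta/r$, and $|u+\log\delta_X|\leq C$.
By Richberg's theorem \cite{R} there is a smooth $u_X$ with $u\leq u_X\leq u+1$ and $dd^cu_X\geq-(C+1)\theta/r$.
\qed

\section{Proof of Theorem \ref{thm:depth}}

Let $K$ and $F$ be as in the theorem.
In this section $H\subset F$ denotes a pseudoconcave subset of $U_a$ whose depth is finite and large.
Constants may depend on $a$, $K$ and $F$, but never on $H$.

\subsection{A point at which $K$ passes close to $H$}

Fix a chart, and let $A_\nu=\{w_1=0\}$. In a nodal chart we allow the two coordinates to be interchanged.
Choose $\ell_*$ so large that $\{\ell_\nu\geq\ell_*\}$ is a thin neighborhood of $A_\nu$ contained in $U_a\cup A$.
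Let $0\leq\chi\leq1$ be a cut-off function on the unit disc which equals $1$ on $\{|w_2|\leq1/2\}$.
For $|c|\leq e^{-1}$, define $d_c$ on $\{\ell_\nu\geq\ell_*\}$ by $d_c=|w_2-c|^{\chi(w_2)}$ on the unit bidisc, and by $d_c=1$ elsewhere.
For $0<\eta\leq1/10$, let $m(c,\eta)$ be the supremum of $\ell_*$ and of the values of $\ell_\nu$ on $H\cap\{|w_2-c|\leq\eta\}$.

\begin{lemma}\label{lem:slope}
On $H\cap\{\ell_\nu\geq\ell_*\}$ we have $\ell_\nu\leq m(c,\eta)+C+C\log^+(d_c/\eta)$.
\end{lemma}

\begin{proof}
The form $-dd^c\log d_c$ extends smoothly across $\{w_2=c\}$, and its extension has positive integral over $A_\nu$.
Solve a Laplace equation on $A_\nu$, extend the solution smoothly, and add a large multiple of $|s_\nu|^2$.
This gives smooth functions $f_c$, bounded uniformly in $c$, with $dd^c(f_c-\log d_c)\geq C^{-1}\omega_0$ on $\{\ell_\nu\geq\ell_*,\ d_c>0\}$, provided that $\ell_*$ is large.
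Thus $G=\kappa_0\ell_\nu+f_c-\log d_c$ is strictly psh there for a fixed small $\kappa_0>0$.

Write $m=m(c,\eta)$. The set $H\cap\{\ell_\nu\geq m+1\}$ is compact, and $d_c\geq\eta$ on it.
If it is not empty, Lemma \ref{lem:slod} shows that $G$ attains its maximum on it at a point where $\ell_\nu=m+1$.
Hence $\kappa_0\ell_\nu-\log d_c\leq\kappa_0m-\log\eta+C$ on this set.
\end{proof}

We say that a chart $B$ is \emph{adapted} to $z$ if $z\in B$ and, in the nodal case, $y_1(z)\geq y_2(z)$.
Then $\ell_\nu(z)=y_1(z)+O(1)$ is comparable to $r(z)$.
Put $\eta(z)=\sigma_2(z)|w_2(z)|$ in a nodal chart and $\eta(z)=\sigma_2(z)$ in a regular chart.
Note that $\log(1/\eta(z))\leq Cr(z)$.

\begin{proposition}\label{prop:exit}
There are a point $z\in K$ with $r(z)\geq C^{-1}\sup_Hr$ and a chart adapted to $z$ such that:\\
$(i)$ Some point of $H$ satisfies $|w_2-w_2(z)|\leq\eta(z)$ and $|y_1-y_1(z)|\leq C$.\\
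$(ii)$ Every point of $H\cap B^*$ satisfies $y_1\leq y_1(z)+C+C\log^+\big(|w_2-w_2(z)|/\eta(z)\big)$.
\end{proposition}

\begin{proof}
Write $R=\sup_Hr$. For a point $z$ of large depth and an adapted chart, put
\[
e(z)=m(w_2(z),\eta(z))-\ell_\nu(z).
\]
Call $z$ \emph{inner} if $e(z)\leq0$ for some adapted chart.
All points with $r\geq CR$ are inner.

Conversely, if $z$ is inner, Lemma \ref{lem:slope} gives $\ell_\nu<Cr(z)$ on $H$.
At a node of $A_\nu$, apply the lemma to the other branch with $c=0$ and $\eta=e^{-Cr(z)}$.
Then $m(c,\eta)=\ell_*$, and we obtain the same kind of bound for the neighboring component.
Since $A$ is connected, we conclude that $R<C_2r(z)$ for some $C_2$.

Take an inner point $p\in K$.
Its connected component $K_0$ in the compact set $K\cap\{R/C_2\leq r\leq r(p)+1\}$ meets $\{r=R/C_2\}$.
Otherwise $p$ would lie in an open and closed subset missing that level, and the strictly psh function $-r$ would have a local maximum on $K$.
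Thus $K_0$ contains both inner and non-inner points.
So it contains an inner point $z_0$ and a non-inner point $z$ as close to each other as we please.
Take adapted charts with $e(z_0)\leq0<e(z)$. We claim that $e(z)\leq C$.

Suppose first that the two charts belong to the same component $A_\nu$.
Consider a point with $\ell_\nu\geq\ell_\nu(z)$ and $|w_2-w_2(z)|\leq\eta(z)$ in the chart of $z$.
It satisfies $|w_2-w_2(z_0)|\leq C\eta(z_0)$ in the chart of $z_0$.
Indeed, if the charts differ, then both values of $\eta$ are comparable to $r^{-2}$, while $w_1$ is exponentially small.
So the claim follows from Lemma \ref{lem:slope}.

Otherwise the two charts are one nodal chart with the coordinates interchanged, and $|y_1-y_2|\leq1$ at both points.
Use the numbering of $z_0$. Then $\eta(z_0)$ is comparable to $|w_2(z_0)|$.
By Lemma \ref{lem:slope}, $H$ misses the bidisc $\{y_1\geq y_1(z_0)+C,\ y_2\geq y_2(z_0)\}$.
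Apply the lemma to the other branch with $c=0$ and $\eta=e^{-y_1(z_0)-C}$, for which $m(c,\eta)\leq y_2(z_0)$.
It gives $y_2\leq y_2(z)+C$ on $H\cap\{|w_1|\leq2|w_1(z)|\}$, and the claim follows again.

Now $0<e(z)\leq C$ gives $(i)$, and Lemma \ref{lem:slope} gives $(ii)$.
\end{proof}

\subsection{Construction of a function separating $H$ from $K$}

Put $a_1=a+C_0$ and $a_2=a_1+3$. For a complex-valued function $h$ and a $(1,1)$-form $\alpha$, we have
\begin{equation}\label{eq:stokes}
(|\partial h|^2-|\partial\overline h|^2)\wedge\alpha=i\,dh\wedge d\overline h\wedge\alpha .
\end{equation}

\begin{proposition}\label{prop:h}
There are constants $\epsilon,C>0$ with the following property.
For each $H$ there are a locally Lipschitz function $h\colon U_{a_2}\to\C$, equal to $0$ near $H$ and to $1$ near $K$, and a smooth function $\psi\geq0$ on $U_{a_2}\setminus(H\cup K)$ with $e^\psi\geq C^{-1}\delta_{H\cup K}^{-\epsilon}$, such that
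\[
T:=e^\psi|\partial\overline h|^2,\qquad S:=T+|\partial h|^2
\]
satisfy the following on $U_{a_2}$:\\
$(i)$ $\mu:=dd^cT+\frac{1}{8r}\theta\wedge T$ is a positive measure, and $\int r\,d\mu\leq C$.\\
$(ii)$ $\int S\wedge\theta\leq C$, and $\int_{\{R/2\leq r\leq2R\}}S\wedge\omega_1\leq CR$ for all $R\geq1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the data.}
Independently of $H$, fix a smooth function $h_*\colon U_a\to[0,1]$ which is $0$ near $F$ and $1$ near $K$.
Fix also a smooth real function $\vartheta=\vartheta(r)$ which is $0$ for $r\leq a_1+1$ and $1$ for $r\geq a_1+2$.
The set $E={\rm Supp}\,d\vartheta\cap{\rm Supp}\,dh_*$ is compact and disjoint from $F\cup K$.

Let $\psi$ be $\epsilon$ times a regularized maximum of $u_H+u_K$ and a large constant.
By Theorem \ref{thm:dist} we can choose this constant and $\epsilon$ independently of $H$, so that $\psi$ is a fixed constant near $E$ and
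\[
dd^c\psi\geq-\theta/(8r)\quad\text{on }U_{a_1}\setminus(H\cup K).
\]
The lower bound for $e^\psi$ also follows from that theorem.

Cutting off $1-h_*$ at a depth beyond that of $H$, we get a real function $h_0$ which is $0$ near $H$, and is $1$ near $K$ and for large $r$.
The form $\beta_0=\vartheta\,\db h_0$ has compact support in $U_{a_1}\setminus(H\cup K)$.
Moreover $\db\beta_0=\db\vartheta\wedge\db h_*$ is supported in $E$ and independent of $H$.

The function $\psi-r+(r-a_1)^{-1}$ is psh and tends to $+\infty$ at $H\cup K\cup\{r=a_1\}$.
Subtracting a large regular value, we obtain a psh defining function $\varrho$ of a smoothly bounded open set $D=\{\varrho<0\}$ containing ${\rm Supp}\,\beta_0$.

For $R\geq1$, put
\[
\gamma_R(t)=2\big(\sqrt{R(t+R)}-R\big),\qquad
\alpha_R=-dd^c\gamma_R(r)=\gamma_R'\theta-\gamma_R''|\partial r|^2 .
\]
The $\alpha_R$ are K\"ahler forms with $\alpha_R\leq C_R\alpha_1$. We have $\gamma_R(t)\leq2t\gamma_R'(t)$. As $R\to\infty$, $\gamma_R(t)\uparrow t$ and $\gamma_R'\uparrow1$.

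\emph{Step 2: minimization.}
Give $(0,1)$-forms on $D$ the squared norm $\int e^\psi|\overline\beta|^2\wedge\alpha_1$.
Let $\beta$ be the projection of $\beta_0$ to the orthogonal complement of $\db C_0^\infty(D)$.
By (\ref{eq:stokes}) and $\psi\geq0$, the norm of $\db v$ controls the Dirichlet norm of $v\in C_0^\infty(D)$.
Each component of $U_a$ meets $\{r<a_1\}$, where such $v$ vanish.
Hence, by the Poincar\'e inequality, $\beta=\beta_0-\db v$, where $v$ is a limit of functions in $C_0^\infty(D)$ both in the Dirichlet norm and in $W^{1,2}_{\rm loc}(U_a)$.

Orthogonality means that
\[
Q\wedge\alpha_1=0,\qquad\text{where }Q:=ie^{-\psi}\partial(e^\psi\beta).
\]
This is a scalar elliptic equation for $v$ with Dirichlet boundary condition. So $v$ is smooth up to $\partial D\subset U_a$ and vanishes there.
Extend $v$ and $\beta$ by $0$, and put
\[
h=\vartheta h_0-v,\qquad T=e^\psi|\overline\beta|^2
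\]
on $U_a$. Then $\db h=\beta+h_0\db\vartheta$. Thus on $U_{a_2}$ the function $h$ has the required values and $T$ is the form in the statement. Also $\int T\wedge\alpha_1<\infty$.

\emph{Step 3: the Bochner formula.}
On $D\setminus E$ we have $\db\beta=0$, and differentiation gives
\[
\db T=-e^\psi\,\overline Q\wedge\beta,\qquad
dd^cT=dd^c\psi\wedge T-e^\psi\,Q\wedge\overline Q .
\]
Since $Q$ is a primitive $(1,1)$-form on a surface, $-Q\wedge\overline Q\geq0$.
Near $E$ there are additional terms. They are products of $\beta$ or $\overline\beta$ with first derivatives of the fixed form $\db\beta_0$ or its conjugate, and a multiple of $\db\beta_0\wedge\partial\overline{\beta_0}$.
So they are bounded by $C(1+\|\beta\|)\theta^2$, where $\|\beta\|$ is the pointwise norm.

Near $\partial D$ write $v=-g\varrho$, so that $\beta=g\,\db\varrho$ on $\partial D$.
As $\db\varrho\wedge T=0$ there, extension by zero adds no boundary term to $\db T$.
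To $dd^cT$ it adds the Dirac mass in the variable $\varrho$ multiplied by
\[
-i\partial\varrho\wedge\db T=e^\psi|g|^2\,dd^c\varrho\wedge|\partial\varrho|^2\geq0 .
\]
Therefore
\[
\mu:=dd^cT+\frac1{8r}\theta\wedge T+C(1+\|\beta\|)\,1_E\,\theta^2
\]
is a positive measure on $U_a$. On $U_{a_2}$ it is the one in $(i)$.

\emph{Step 4: the estimates.}
Apply $\mu$ to $\gamma_R(r)\chi(r/m)$, where $\chi$ is a cut-off function equal to $1$ near $0$, and let $m\to\infty$.
The Hessians of these functions are bounded by $C_R\alpha_1$ uniformly in $m$, so we may pass to the limit.
Since $\gamma_R(r)\theta/(8r)\leq\alpha_R/4$, we obtain
\[
\int\gamma_R(r)\,d\mu+\frac34\int T\wedge\alpha_R\leq C\int_E(1+\|\beta\|)\,\theta^2\leq C+C\Big(\int T\wedge\alpha_R\Big)^{1/2},
\]
with $C$ independent of $R\geq1$.
Hence both integrals on the left are at most $C$.

The function $\vartheta h_0$ is real and its differential has compact support.
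So (\ref{eq:stokes}), Stokes' theorem and the approximation of $v$ give
\[
\int|\partial h|^2\wedge\alpha_R=\int|\partial\overline h|^2\wedge\alpha_R\leq2\int T\wedge\alpha_R+C .
\]
Thus $\int S\wedge\alpha_R\leq C$. Letting $R\to\infty$ proves $(i)$ and the first part of $(ii)$.
The second part holds because $\omega_1\leq CR\,\alpha_R$ on $\{R/2\leq r\leq2R\}$, by Lemma \ref{lem:forms}.
\end{proof}

The next lemma localizes these estimates.
Let $z$ be a point of large depth $R=r(z)$, with an adapted chart belonging to $A_\nu$. Put
\[
W=\{|\ell_\nu/\ell_\nu(z)-1|\leq1/2,\ |r/R-1|\leq1/2\},
\]
and define $W'$ in the same way with $1/8$ in place of $1/2$.

\begin{lemma}\label{lem:barrier}
Let $\kappa,\Lambda>0$. Let $g$ be a smooth function on $W$ such that $|g|\leq\kappa R$ and
$\alpha:=dd^cg+\Lambda\theta+\kappa R^{-1}\omega_1\geq0$. Then
\[
\int_{W'}S\wedge\alpha\leq C\kappa+C\Lambda\int_WS\wedge\theta .
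\]
\end{lemma}

\begin{proof}
Put $\phi=16\kappa R\big((\ell_\nu/\ell_\nu(z)-1)^2+(r/R-1)^2\big)$.
On $W$ we have $dd^c\phi\leq C\kappa(\theta+R^{-1}\omega_1)$.
The function $g+2\kappa R-\phi$ is negative on $\partial W$ and at least $\kappa R/2$ on $W'$.
Compose it with a smooth convex function which vanishes on $(-\infty,0]$ and has derivative $1$ on $[\kappa R/2,\infty)$.
We obtain a function $0\leq\Phi\leq3\kappa R$ with compact support in the interior of $W$.
For $\alpha'=\Lambda\theta+C\kappa(\theta+R^{-1}\omega_1)$, the form $dd^c\Phi+\alpha'$ is non-negative on $W$ and at least $\alpha$ on $W'$.

By Proposition \ref{prop:h} $(i)$, $\int T\wedge dd^c\Phi\leq\int\Phi\,d\mu\leq C\kappa$.
By (\ref{eq:stokes}), $\int|\partial h|^2\wedge dd^c\Phi=\int|\partial\overline h|^2\wedge dd^c\Phi$.
Since $|\partial\overline h|^2\leq T$, these two facts give
\[
\int_WS\wedge(dd^c\Phi+\alpha')\leq C\kappa+2\int_WS\wedge\alpha' .
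\]
Now use Proposition \ref{prop:h} $(ii)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:depth}}

Suppose that $H_n\subset F$ are pseudoconcave sets whose depths are finite and tend to infinity.
Let $z_n\in K$ be the point given by Proposition \ref{prop:exit} for $H_n$, and put $R_n=r(z_n)$.
Passing to a subsequence, we may assume that $R_{n+1}\geq4R_n$ and that the adapted chart is always the same.
In the nodal case we may also assume that $y_2(z_n)/y_1(z_n)\to\lambda\in[0,1]$. In the regular case put $\lambda=0$.

For each $k$, apply Proposition \ref{prop:h} to $H=H_{k+1}\cup\dots\cup H_{2k}$.
The sets $W$ attached to the points $z_n$ are disjoint. So there is $n=n(k)\in\{k+1,\dots,2k\}$ for which
\begin{equation}\label{eq:small}
\int_WS\wedge\theta\leq C/k .
\end{equation}
We study $h$ near this point $z=z_{n(k)}$, of depth $R=R_{n(k)}$, as $k\to\infty$.

Introduce coordinates $\tau\in\C^2$ by
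\[
\zeta_j=\zeta_j(z)+\sigma_j(z)\tau_j .
\]
For each $L$ and all large $k$, this defines a local biholomorphism from $\{|\tau|\leq L\}$ into $B^*\cap W'$.
Its multiplicity is bounded in terms of $L$, and it is injective on balls of radius $2$.
Moreover $\sigma_j/\sigma_j(z)\to1$ uniformly on $\{|\tau|\leq L\}$.
We pull everything back by this map.

\subsubsection{Bounds on unit balls}

Let $|\tau'|\leq L-2$, and let $z'$ be the corresponding point.
We apply Lemma \ref{lem:barrier}, with $\kappa$ and $\Lambda$ large constants, to
\[
g_1=\big(1+(\ell_\nu-\ell_\nu(z'))^2\big)^{1/2},\qquad
g_2=\log\big(d_{w_2(z')}^2+\eta(z')^2\big).
\]
Both functions are $O(R)$ and satisfy $dd^cg_j\geq-C\omega_0$ on $W$.
On $\{|\tau-\tau'|\leq2\}$, the corresponding forms $\alpha$ are at least $C^{-1}|\partial\ell_\nu|^2$ and $C^{-1}|d\tau_2|^2$ respectively.
Also $2\partial\ell_\nu=\sigma_1(z)d\tau_1+o(1)$ there, and $\sigma_1(z)\geq1/2$. Hence
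\begin{equation}\label{eq:mass}
\int_{\{|\tau-\tau'|\leq2\}}S\wedge dd^c|\tau|^2\leq C
\end{equation}
for large $k$, with $C$ independent of $L$ and $\tau'$.

Suppose in addition that $z'\in H\cup K$, so that $T=0$ near $\tau'$. Write $s=|\tau-\tau'|$.
Let $\Phi\leq0$ be $\log s+s-3$ multiplied by a cut-off function which equals $1$ for $s\leq1$ and is supported in $\{s<2\}$.
Since $\mu\geq0$,
\[
\int T\wedge dd^c\Phi\leq\int\frac{|\Phi|}{8r}\,\theta\wedge T .
\]
On $\{s\leq1\}$ we have $|\Phi|\theta/(8r)\leq dd^cs$ for large $k$, because $\theta\leq C\,dd^c|\tau|^2$ and $dd^cs\geq(4s)^{-1}dd^c|\tau|^2$.
Together with (\ref{eq:mass}) this gives $\int_{\{s\leq1\}}T\wedge dd^c\log s\leq C$.

Up to a constant factor, $dd^c\log s$ is the average of the currents of integration over the complex lines through $\tau'$. Moreover $e^\psi\geq C^{-1}s^{-\epsilon}$.
Thus the average over unit vectors $\xi$ of
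\[
I(\xi)=\int_{\{|x|\leq1\}}|x|^{-\epsilon}\Big|\frac{\partial}{\partial\overline x}h(\tau'+x\xi)\Big|^2\,i\,dx\wedge d\overline x
\]
is at most $C$.
By the Cauchy--Pompeiu formula and the Schwarz inequality, the mean of $h(\tau'+x\xi)$ over $\{|x|=t\}$ differs from $h(\tau')$ by at most $Ct^{\epsilon/2}I(\xi)^{1/2}$.
Let $M_th(\tau')$ denote the mean of $h$ over the ball of radius $t$ centered at $\tau'$. We have shown that
\begin{equation}\label{eq:mean}
|M_th(\tau')-h(\tau')|\leq Ct^{\epsilon/2}\qquad(z'\in H\cup K,\ 0<t\leq1),
\end{equation}
again with $C$ independent of $L$.

\subsubsection{The limit}

By (\ref{eq:mass}), and by (\ref{eq:mean}) at $\tau'=0$, the functions $h$ are bounded in $W^{1,2}_{\rm loc}(\C^2)$.
Along a subsequence they converge weakly in this space, and strongly in $L^2_{\rm loc}$, to a function $h_\infty$.
We may also assume that the sets $H_{n(k)}$ converge to a closed set $H_\infty\subset\C^2$.
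This set is pseudoconcave, and it is not empty by Proposition \ref{prop:exit} $(i)$.
By (\ref{eq:mean}) we can fix $t>0$ such that
\begin{equation}\label{eq:limit}
|M_th_\infty(0)-1|\leq1/3,\qquad|M_th_\infty|\leq1/3\ \text{ on }H_\infty .
\end{equation}

Put $\mathbf v=(1,0)$ if $\lambda=0$, and $\mathbf v=(\lambda,1)$ if $\lambda>0$.
We claim that $h_\infty$ is invariant under the translations by $\C\mathbf v$.

If $\lambda=0$, then $\log(1/\eta(z))=o(R)$.
So Lemma \ref{lem:barrier} applies to $g_2$, for $z'=z$, with $\kappa=o(1)$ and $\Lambda=C$.
By (\ref{eq:small}), $\int_{\{|\tau|\leq L\}}S\wedge|d\tau_2|^2\to0$ for each $L$.
As $S\geq|\partial h|^2+|\partial\overline h|^2$, both $\partial h_\infty/\partial\tau_1$ and $\partial h_\infty/\partial\overline\tau_1$ vanish.

If $\lambda>0$, consider the pluriharmonic function $l=(y_2(z)y_1-y_1(z)y_2)/|y(z)|$ in the nodal chart, and fix a small $\kappa>0$.
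On $W\cap\{|l|\leq\kappa R\}$ both $y_j$ are comparable to $R$, and $y/|y|$ differs from $y(z)/|y(z)|$ by $O(\kappa)$.
Hence Lemma \ref{lem:forms} gives $|\partial l|^2\leq CR\theta+C\kappa^2\omega_1$ there.
Let $\chi$ be a cut-off function on $(-1,1)$ which equals $1$ near $0$. Put $g=\chi(l/(\kappa R))\sqrt{1+l^2}$, extended by $0$ to $W$. Then
\[
|g|\leq C\kappa R,\qquad dd^cg\geq-C\kappa^{-1}\theta-C\kappa R^{-1}\omega_1 .
\]
On $\{|\tau|\leq L\}$ we have $dd^cg\geq C_L^{-1}|\partial l|^2$ for large $k$. So Lemma \ref{lem:barrier} and (\ref{eq:small}) give
\[
\int_{\{|\tau|\leq L\}}S\wedge|\partial l|^2\leq C_L\big(\kappa+(\kappa k)^{-1}\big).
\]
Let $k\to\infty$ and then $\kappa\to0$.
Since $\partial l$ tends to a non-zero multiple of $d\tau_1-\lambda\,d\tau_2$, the claim follows.

\subsubsection{The contradiction}

By Proposition \ref{prop:exit} $(ii)$, $H_\infty$ misses the open set
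\[
G=\begin{cases}\{{\rm Re}\,\tau_1>C+C\log^+|\tau_2|\}&(\lambda=0)\\
\{{\rm Re}\,\tau_1>C,\ {\rm Re}\,\tau_2>0\}&(\lambda>0).\end{cases}
\]
In both cases $G$ is connected and meets every complex line parallel to $\mathbf v$.

We claim that $H_\infty+\C\mathbf v$ is dense in $\C^2$.
Let $G'$ be the component of $\C^2\setminus H_\infty$ containing $G$. It is pseudoconvex.
Let $d(\tau)\in(0,\infty]$ be the radius of the largest disc in $G'$ centered at $\tau$ and parallel to $\mathbf v$.
By Hartogs' theorem, $-\log d$ is psh or identically $-\infty$ on $G'$.
If the claim failed, $d$ would be infinite on a non-empty open subset of $G$, and hence on all of $G'$.
Then every line parallel to $\mathbf v$ would miss $H_\infty$, although $H_\infty$ is not empty.

The function $M_th_\infty$ is continuous and invariant under $\C\mathbf v$.
So the second inequality in (\ref{eq:limit}) holds on all of $\C^2$, which contradicts the first.
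\qed

\section{Proof of Theorem \ref{thm:main} and application to Question \ref{q}}

\subsection{Proof of Theorem \ref{thm:main}}

Holomorphic functions on a normal surface extend across points, so the conditions are necessary.
Conversely, assume that they hold.
By \cite{AN}, an open subset of a Stein space with isolated singularities is Stein if it is locally Stein at every boundary point.
So it is enough to show that $\Omega$ is locally Stein at each singular point $o\in\partial\Omega$.

For large $a$, the set $K=U_a\setminus\Omega$ is pseudoconcave in $U_a$.
It has infinite depth because $o$ is not isolated in $Y\setminus\Omega$.
Put $a_1=a+C_0$ and $\Omega'=\Omega\cap U_{a_1}$.
By Theorem \ref{thm:dist},
\[
\Phi=u_K-r+(r-a_1)^{-1}
\]
is smooth and strictly psh on $\Omega'$. All the sets $\{\Phi\leq c,\ r\leq R\}$ are compact in $\Omega'$.

Let $L\subset\Omega'$ be compact and non-empty, and put $c=\max_L\Phi$ and $a'=\max_Lr$.
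By Lemma \ref{lem:slod}, every compact set $H\subset\Omega'$ which is pseudoconcave off $L$ lies in $F=\{\Phi\leq c\}$.
Moreover $H\cap U_{a'}$ is pseudoconcave in $U_{a'}$ and has finite depth.
Theorem \ref{thm:depth}, applied to $K\cap U_{a'}$ and $F\cap U_{a'}$, bounds these depths.
Hence all such $H$ lie in one compact subset of $\Omega'$.
Since $e^{-r}$ is positive and strictly psh, $\Omega'$ is Stein by Lemma \ref{lem:stein}.
\qed

\subsection{Proof of Corollary \ref{cor}}

$(i)$ Let $\Omega\subset Y$ be a domain of holomorphy.
This means that there are no non-empty open set $V_1\subset\Omega$ and connected open set $V_2\supset V_1$, with $V_2\not\subset\Omega$, such that $f|_{V_1}$ extends holomorphically to $V_2$ for every $f\in\mathcal{O}(\Omega)$.
In particular, in a coordinate ball of $Y_{\rm reg}$, the set $\Omega$ contains each embedded bidisc of which it contains a Hartogs figure.
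By Oka's theorem, $\Omega$ is locally Stein at non-singular points.
By normality, $Y\setminus\Omega$ has no isolated point.
So Theorem \ref{thm:main} applies.

$(ii)$ A reduced complex space is Stein if and only if its normalization is Stein (\cite{N2}).
Open subsets of Stein spaces of dimension at most one are Stein.
So we may assume that the ambient space $Y$ is a normal Stein surface.
By the Behnke--Stein theorem, $\Omega=\bigcup_j\Omega_j$ is locally Stein at non-singular points.

Suppose that $o$ is an isolated point of $Y\setminus\Omega$.
For large $a$, the compact set $\{a\leq r\leq a+1\}$ lies in some $\Omega_j$.
Then the pseudoconcave set $U_a\setminus\Omega_j$ is empty, since otherwise $-r$ would attain a maximum on it.
Thus $o$ is an isolated point of the complement of the Stein open set $\Omega_j$, which is impossible.
Hence $\Omega$ is Stein by Theorem \ref{thm:main}.
\qed

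\begin{thebibliography}{CT2}

\bibitem[A]{A} Y. Alaoui, On the Levi problem with singularities, arXiv:math/0101104.

\bibitem[AN]{AN} A. Andreotti and R. Narasimhan, Oka's Heftungslemma and the Levi problem for complex spaces, Trans. Amer. Math. Soc. {\bf 111} (1964), 345--366.

\bibitem[B]{B} B. Berndtsson, The extension theorem of Ohsawa--Takegoshi and the theorem of Donnelly--Fefferman, Ann. Inst. Fourier {\bf 46} (1996), 1083--1094.

\bibitem[C]{C} M. Col\c{t}oiu, The Levi problem on Stein spaces with singularities. A survey, arXiv:0905.2343.

\bibitem[CT1]{CT1} M. Col\c{t}oiu and M. Tib\u{a}r, Steinness of the universal covering of the complement of a 2-dimensional complex singularity, Math. Ann. {\bf 326} (2003), 95--104.

\bibitem[CT2]{CT2} M. Col\c{t}oiu and M. Tib\u{a}r, On the disk theorem, Math. Ann. {\bf 345} (2009), 175--183.

\bibitem[E]{E} G. Elencwajg, Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes, Ann. Inst. Fourier {\bf 25} (1975), 295--314.

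\bibitem[FN]{FN} J. E. Forn{\ae}ss and R. Narasimhan, The Levi problem on complex spaces with singularities, Math. Ann. {\bf 248} (1980), 47--72.

\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, Harmonic currents of finite energy and laminations, Geom. Funct. Anal. {\bf 15} (2005), 962--1003.

\bibitem[G]{G} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. {\bf 146} (1962), 331--368.

\bibitem[GR]{GR} H. Grauert and R. Remmert, Konvexit\"at in der komplexen Analysis, Comment. Math. Helv. {\bf 31} (1956), 152--183.

\bibitem[K]{K} T. Koike, Ueda theory for compact curves with nodes, Indiana Univ. Math. J. {\bf 66} (2017), 845--876.

\bibitem[KO]{KO} Y. Kusakabe and T. Ohsawa, Holomorphic interpolation and the Levi problem, arXiv:2611.10807.

\bibitem[NR]{NR} T. Napier and M. Ramachandran, Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems, Geom. Funct. Anal. {\bf 5} (1995), 809--851.

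\bibitem[N1]{N1} R. Narasimhan, The Levi problem for complex spaces II, Math. Ann. {\bf 146} (1962), 195--216.

\bibitem[N2]{N2} R. Narasimhan, A note on Stein spaces and their normalisations, Ann. Scuola Norm. Sup. Pisa {\bf 16} (1962), 327--333.

\bibitem[R]{R} R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. {\bf 175} (1968), 257--286.

\bibitem[Sim]{Sim} R. R. Simha, On the complement of a curve on a Stein space of dimension two, Math. Z. {\bf 82} (1963), 63--66.

\bibitem[Siu]{Siu} Y.-T. Siu, Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems, J. Differential Geom. {\bf 17} (1982), 55--138.

\bibitem[S\l]{Sl} Z. S\l odkowski, Local maximum property and $q$-plurisubharmonic functions in uniform algebras, J. Math. Anal. Appl. {\bf 115} (1986), 105--130.

\bibitem[T]{T} A. Takeuchi, Domaines pseudoconvexes sur les vari\'et\'es k\"ahl\'eriennes, J. Math. Kyoto Univ. {\bf 6} (1967), 323--357.

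\bibitem[U83]{U83} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. {\bf 22} (1983), 583--607.

\bibitem[U91]{U91} T. Ueda, Neighborhood of a rational curve with a node, Publ. Res. Inst. Math. Sci. {\bf 27} (1991), 681--693.

\end{thebibliography}

\end{document}
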